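\documentclass[a4paper,11pt,oneside]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\so}{\operatorname{SO}}
\newcommand{\oo}{\operatorname{O}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\SC}{\mathcal{C}}
\newcommand{\SE}{\mathcal{E}}
\newcommand{\SU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\go}{\rightsquigarrow}
\newcommand{\nm}[1]{\lVert #1\rVert}

\numberwithin{equation}{section}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{que}[equation]{Question}

\begin{document}

\title[Closed $2$-transitive groups of homeomorphisms]{A closed
$2$-transitive group of homeomorphisms with enough diffeomorphisms is
a Lie group or is $n$-transitive}
\author{Claude}
\date{Autonomous unpublished manuscript}


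\begin{abstract}
Let $X$ be a closed connected manifold of dimension at least~$2$, and
let $G$ be a closed $2$-transitive group of homeomorphisms of~$X$.
Suppose that the $C^1$ diffeomorphisms belonging to~$G$ act
transitively. We prove that $G$ is a Lie group, or else is
$n$-transitive for every~$n$.

It follows that a closed group of homeomorphisms of~$S^d$, $d\geq2$,
that contains the rotations is a Lie group, or is $n$-transitive for
every~$n$ on the sphere or on the projective space.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $X$ be a closed connected smooth manifold, and endow its group of
homeomorphisms $\Homeo(X)$ with the topology of uniform convergence.
We are interested in the closed subgroups~$G$ of~$\Homeo(X)$, and in
the number of points that such a group can move independently.

Denote by $F_n(X)$ the space of $n$-tuples of distinct points of~$X$.
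The group~$G$ is \emph{$n$-transitive} if it acts transitively
on~$F_n(X)$. It is \emph{highly transitive} if it is $n$-transitive
for every~$n$. When $\dim X\geq2$, the familiar closed $2$-transitive
groups are of two kinds:
\begin{itemize}
\item Lie groups, such as the M\"obius group of the sphere~$S^d$ and
the projective group of~$\P^d(\R)$, and
\item highly transitive groups, such as $\Homeo(X)$ and the group of
homeomorphisms that preserve a volume.
\end{itemize}
The groups of the first kind were classified by Tits~\cite{Ti55}, see
also~\cite{Kr03}. They act on spheres and projective spaces, and none
of them is $4$-transitive.

Much less is known about closed groups that are not locally compact.
Ghys asked for a list of the closed transitive groups of the
circle~\cite{Gh01}, and Giblin and Markovic determined those that
contain a nonconstant path~\cite{GM06}. In higher dimension, the
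problem was taken up by Le~Roux~\cite{LR14}, who proved a maximality
theorem for the volume preserving group, and by Kwakkel and
Tal~\cite{KT13}, who studied the groups of the sphere~$S^2$ that
contain the rotations. Any classification of that sort has to decide
the following point.

\begin{que}\label{que:main}
Let $G$ be a closed $2$-transitive subgroup of~$\Homeo(X)$, where
$\dim X\geq2$. Suppose that $G$ contains a Lie group acting smoothly
and transitively, for instance that $X$ is a sphere and that $G$
contains the rotations. Must $G$ be of one of the two kinds above?
\end{que}

The difficulty is that the other elements of~$G$ are merely
continuous, so that one cannot argue with a Lie algebra of vector
fields. The closest result that we know of is due to Lakatos and Tal.

\begin{theo}[\cite{LT24}]\label{theo:LT}
A closed group of orientation preserving homeomorphisms of~$S^2$ that
strictly contains the M\"obius group is $4$-transitive.\qed
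\end{theo}

We answer Question~\ref{que:main} in the affirmative, for all
manifolds and under a weaker hypothesis.

\begin{theo}\label{theo:main}
Let $X$ be a closed connected smooth manifold of dimension at
least~$2$, and let $G$ be a closed $2$-transitive subgroup
of~$\Homeo(X)$. Suppose that $G\cap\Diff^1(X)$ acts transitively
on~$X$. Then $G$ is a Lie group or is highly transitive.
\end{theo}

Here is the plan of the proof. If $G$ is not a Lie group, then some
limits of graphs of elements of~$G$ are multivalued. They give rise to
small closed relations on~$X$, which we call moves. Suppose that we
already control $n$~points, and apply a move to $n+1$~points. We can
choose where $n$ of them go, but the last one is displaced in an
unknown way. Since $n\geq2$, we correct two errors for each error that
we create, and repeating the same move brings all the points close to
their targets (see Lemma~\ref{lem:pursuit}). This gives control of
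$n+1$~points, provided that arbitrarily small moves can be iterated to
cover a definite distance (see Theorem~\ref{theo:local}).

The latter property is established in Section~\ref{sec:perc}. The
diffeomorphisms in~$G$ produce a long chain of small moves, all
different from one another. The theorem of Alon, Frankl and Lov\'asz
on Kneser hypergraphs~\cite{AFL86} then allows us to pass from that
chain to the powers of a single move.

The compactification of a group of homeomorphisms by closed relations
is classical, see~\cite{Us01}. Colouring theorems of Borsuk--Ulam type
have been applied to large topological groups before, for another
purpose, by Farah and Solecki~\cite{FS08}.

Differentiability is used in one place only, namely in
Lemma~\ref{lem:chain}. We have not been able to do without it, and we
leave the following question open.

\begin{que}
Does Theorem~\ref{theo:main} hold without the hypothesis
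on~$G\cap\Diff^1(X)$?
\end{que}

On a sphere, the hypothesis of $2$-transitivity can be dropped as soon
as the rotations are present. We prove the following statement in
Section~\ref{sec:sphere}.

\begin{theo}\label{theo:sphere}
Let $d\geq2$, and let $G$ be a closed subgroup of~$\Homeo(S^d)$
containing~$\so_{d+1}(\R)$. Then one of the following holds.
\begin{enumerate}
\item The group $G$ is a Lie group.
\item The group $G$ is highly transitive on~$S^d$.
\item The group $G$ commutes with the antipodal map and is highly
transitive on~$\P^d(\R)$.
\end{enumerate}
\end{theo}

\section{Local $n$-transitivity of a percolating group}
\label{sec:local}

In this section, $(X,d)$ is any compact metric space and $G$ is a
closed subgroup of~$\Homeo(X)$. In particular, $G$ is a Polish group.
Powers of~$X$ carry the maximum metric and the diagonal action of~$G$.

A \emph{relation} is a nonempty closed subset~$C$ of~$X\times X$. We
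identify a homeomorphism with its graph. We write $C(x)$ for the set
of all~$y$ with $(x,y)\in C$, we write $C^{-1}$ for the transpose
of~$C$, and $DC$ for the composite relation, $C$~being applied first.
Put
$$
\nm{C}=\max\{d(x,y) : (x,y)\in C\},
$$
so that $\nm{DC}\leq\nm{C}+\nm{D}$. The relations form a compact space
for the Hausdorff metric, on which $\nm{\cdot}$ is continuous. If
$C_k\to C$ and $D_k\to D$, then every limit point of the
sequence~$D_kC_k$ is contained in~$DC$, by compactness of~$X$.

Let $V_\eps$ be the set of all $g\in G$ with $\nm{g}\leq\eps$. We say
that $G$ is \emph{locally $n$-transitive} if $V_\eps s$ is a
neighborhood of~$s$, for all $s\in F_n(X)$ and all $\eps>0$. In that
case, whenever $s_k\to s$ in~$F_n(X)$, there are $p_k\in G$ such that
$p_k\to\id$ and $p_ks=s_k$ for large~$k$.

Let $\SC$ be the closure of~$G$ in the space of relations. If
$C\in\SC$, then $C^{-1}\in\SC$, and $C(x)$ is nonempty for all~$x$.
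Hence $C^{-1}C$ is reflexive and symmetric. Let $\SE$ be the smallest
closed set of relations that is stable under composition and contains
$C^{-1}C$ for all $C\in\SC$. Its elements will be called \emph{moves}.
All moves are reflexive, so that a product of moves contains each of
its factors. The set~$\SE$ is stable under transposition and under
conjugation by~$G$, because its set of generators is.

We say that $G$ \emph{percolates} if there is $\eps_0>0$ such that,
for every $\eta>0$, there are a move~$E$ and an integer~$N$ with
$$
\nm{E}<\eta\quad\text{and}\quad\nm{E^N}\geq\eps_0.
$$
Replacing $E$ by $E^{-1}E$, one may require $E$ to be symmetric.

Let $s$ and $t$ be tuples of points of~$X$ of the same length, and let
$C$ be a relation. We write
$$
s\go_C t
$$
if, for every $\gamma>0$, there is $g\in G$ whose graph lies in the
$\gamma$-neighborhood of~$C$ and such that $d(gs,t)<\gamma$. This
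implies that $t_i\in C(s_i)$ for all~$i$. We write $s\go_\eps t$ when
$C$ is the relation $B_\eps=\{(x,y): d(x,y)\leq\eps\}$.

\begin{lem}\label{lem:rules}
The following rules hold.
\begin{enumerate}
\item If $s\go_C u$ and $u\go_D t$, then $s\go_{DC}t$.
\item If $s\go_C t$ and $f\in G$, then $fs\go_{fCf^{-1}}ft$.
\item If $p_ks\go_{C_k}t_k$, where $p_k\to\id$ in~$G$, $C_k\to C$ and
$t_k\to t$, then $s\go_C t$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), choose first $h\in G$ whose graph lies in a small
neighborhood of~$D$, with $hu$ close to~$t$. Choose then $g\in G$
whose graph lies in a small neighborhood of~$C$, with $gs$ so close
to~$u$ that $hgs$ is close to~$t$. By compactness, the graph of~$hg$
lies in any prescribed neighborhood of~$DC$ if the first two
neighborhoods are small enough. Rule~(2) follows from the uniform
continuity of~$f$. For~(3), it suffices to note that the graph
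of~$gp_k$ is within~$\nm{p_k}$ of the graph of~$g$, for all $g\in G$.
\end{proof}

\begin{lem}\label{lem:control}
Suppose that $G$ is locally $n$-transitive. Let $E$ be a move, and let
$s,t\in X^n$. If the sets $E(s_i)$ are pairwise disjoint, and if
$t_i\in E(s_i)$ for all~$i$, then $s\go_E t$.
\end{lem}

\begin{proof}
Let first $C\in\SC$, let $s\in F_n(X)$, and let $t_i\in C(s_i)$. There
are $g_k\in G$ converging to~$C$, and tuples $s^k\to s$ such that
$g_ks^k\to t$. Writing $s^k=p_ks$ with $p_k\to\id$, we get $s\go_C t$
from Lemma~\ref{lem:rules}(3).

We now check that the reflexive relations~$E$ for which the statement
holds include the generators of~$\SE$, and are stable under
composition and limits.

Suppose that $E=C^{-1}C$ with $C\in\SC$. Choose $u_i$
in~$C(s_i)\cap C(t_i)$. If $u_i=u_j$, then $s_j$ belongs to both
$E(s_i)$ and~$E(s_j)$, so that $i=j$. Hence $u\in F_n(X)$. By the
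first paragraph, $s\go_C u$ and $u\go_{C^{-1}}t$.

Suppose that $E=E''E'$, where $E'$ and $E''$ are reflexive and satisfy
the statement. Choose $u_i\in E'(s_i)$ with $t_i\in E''(u_i)$. Both
$E'(s_i)$ and $E''(u_i)$ are contained in~$E(s_i)$. Therefore
$s\go_{E'}u$ and $u\go_{E''}t$.

Suppose, finally, that $E$ is the limit of reflexive relations~$E_k$
satisfying the statement. Choose $s^k\to s$ and $t^k\to t$ with
$t^k_i\in E_k(s^k_i)$. By compactness, the sets $E_k(s_i^k)$ are
pairwise disjoint for large~$k$. Hence $s^k\go_{E_k}t^k$, and
Lemma~\ref{lem:rules}(3) applies again.
\end{proof}

The next lemma is the heart of the matter. It handles one point more
than Lemma~\ref{lem:control}, at the price of an error of size~$\nm{E}$,
however large $N$ may be.

\begin{lem}\label{lem:pursuit}
Suppose that $G$ is locally $n$-transitive, where $n\geq2$. Let $E$ be
a symmetric move, let $(a,b)\in E^N$, and let $z\in X^n$. Put
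$s=(a,z)$ and $t=(b,z)$. If the $n+1$ sets $E^{2N}(s_i)$ are pairwise
disjoint, then there is $u\in X^{n+1}$ such that
$$
s\go_{E^{2N}}u\quad\text{and}\quad d(u,t)\leq\nm{E}.
$$
\end{lem}

\begin{proof}
Suppose that $s\go_{E^k}u$, where $0\leq k<2N$ and $E^0=\id$. The
sets~$E(u_i)$ are pairwise disjoint, since
$E(u_i)\subset E^{2N}(s_i)$. Choose an index~$l$, and choose
$v_i\in E(u_i)$ for all $i\neq l$. Lemma~\ref{lem:control} gives
elements $g_j\in G$, whose graphs lie in smaller and smaller
neighborhoods of~$E$, such that $g_ju_i\to v_i$ for $i\neq l$. Along a
subsequence, $g_ju_l$ converges to some $v_l\in E(u_l)$. Then
$u\go_E v$, and so $s\go_{E^{k+1}}v$. We call the passage from $u$
to~$v$ a \emph{step}. In a step, we choose $l$ and the points~$v_i$
with $i\neq l$, but not the point~$v_l$.

Let $\rho(x,y)$ be the least~$m$ such that $(x,y)\in E^m$. This is a
distance, possibly infinite, because $E$ is symmetric. Put
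$$
\Phi(u)=\sum_i\rho(u_i,t_i),
$$
and say that the index~$i$ is \emph{wrong} if $u_i\neq t_i$. We start
from $u=s$, where $\Phi\leq N$. As long as $\Phi(u)\geq2$, we proceed
as follows.

If at least two indices are wrong, choose two of them, and let $l$ be
a third index. Such an index exists since $n+1\geq3$. Bring each of
the two chosen coordinates one unit closer to its target, and leave
the other coordinates of index $i\neq l$ where they are. The term of
index~$l$ increases by at most~$1$. Hence $\Phi$ decreases.

If only one index~$i$ is wrong, then $\rho(u_i,t_i)\geq2$. Take any
$l\neq i$, bring $u_i$ one unit closer to~$t_i$, and leave the
remaining coordinates where they are. If $v_l=t_l$, then $\Phi$
decreases. Otherwise, $\Phi$ is unchanged and two indices are now
wrong, so that $\Phi$ decreases at the next step.

After at most $2N-2$ steps we have $\Phi(u)\leq1$, and therefore
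$d(u,t)\leq\nm{E}$. Since $E^k\subset E^{2N}$ for $k\leq2N$, the lemma
follows.
\end{proof}

We also need an open mapping lemma. It is standard, and we recall its
proof.

\begin{lem}\label{lem:open}
Suppose that the closure of~$V_\eps s$ is a neighborhood of~$s$, for
all $s\in F_n(X)$ and all $\eps>0$. Then $G$ is locally
$n$-transitive.
\end{lem}

\begin{proof}
Let $U_\eps(s)$ be the interior of the closure of~$V_\eps s$
in~$F_n(X)$. We show that any $t\in U_\eps(s)$ belongs to~$V_{2\eps}s$.
Put $s^0=s$, $s^1=t$ and $\eps_0=\eps$. Suppose that
$s^{k+1}\in U_{\eps_k}(s^k)$. Choose $\eps_{k+1}\in(0,\eps_k/2]$, then
choose $g_k\in V_{\eps_k}$ such that $s^{k+2}=g_ks^k$ belongs
to~$U_{\eps_{k+1}}(s^{k+1})$, and continue.

Each $\eps_{k+1}$ is chosen after $g_0,\ldots,g_{k-1}$. We can
therefore take these numbers so small that the products
$g_{2k}\cdots g_2g_0$ and $g_{2k+1}\cdots g_3g_1$ form Cauchy
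sequences for a complete metric on~$G$. Let $g$ and $h$ be their
limits. Since $d(s^k,s^{k+1})\leq\eps_k$, we have $gs=ht$. Moreover,
$\nm{h^{-1}g}\leq\sum\eps_k\leq2\eps$.
\end{proof}

\begin{theo}\label{theo:local}
Suppose that $G$ is transitive and locally $2$-transitive, and that
$G$ percolates. Then $G$ is locally $n$-transitive for every~$n$.
\end{theo}

\begin{proof}
Note that $G$ is locally $1$-transitive. We assume that $G$ is locally
$n$-transitive, where $n\geq2$, and prove that it is locally
$(n+1)$-transitive.

Let $0<\eps<\eps_0$. We first find points $a$ and $b$ with
$d(a,b)=\eps$ such that
\begin{equation}\label{eq:free}
(a,z)\go_{2\eps}(b,z)\quad\text{and}\quad(b,z)\go_{2\eps}(a,z)
\end{equation}
whenever the mutual distances of $a,z_1,\ldots,z_n$ exceed~$6\eps$.
Choose symmetric moves~$E_j$ with $\nm{E_j}\to0$, each having a power
of norm at least~$\eps_0$. Let $N_j$ be the least integer with
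$\nm{E_j^{N_j}}\geq\eps$. Then $\nm{E_j^{N_j}}\leq\eps+\nm{E_j}$.
Passing to a subsequence, we may assume that some pairs
$(a_j,b_j)\in E_j^{N_j}$ converge to a pair~$(a,b)$ with
$d(a,b)=\eps$, and that the relations~$E_j^{2N_j}$ converge. Their
limit is contained in~$B_{2\eps}$. Write $a_j=p_ja$ with $p_j\to\id$.
For large~$j$, Lemma~\ref{lem:pursuit} applies to the tuples
$(a_j,p_jz)$ and~$(b_j,p_jz)$. It gives
$$
p_j(a,z)\go_{E_j^{2N_j}}u^j,\quad\text{where }u^j\to(b,z).
$$
The first half of~\eqref{eq:free} follows by
Lemma~\ref{lem:rules}(3). The second half is proved in the same way,
the mutual distances of $b,z_1,\ldots,z_n$ being larger than~$5\eps$.

Now let $s=(x,z)\in F_{n+1}(X)$, and let $\theta>0$ be such that the
mutual distances of the coordinates of~$s$ exceed~$10\theta$. We claim
that there is $y\neq x$ such that
\begin{equation}\label{eq:freex}
(x,z')\go_\theta(y,z')\quad\text{and}\quad(y,z')\go_\theta(x,z')
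\quad\text{whenever }d(z,z')\leq2\theta.
\end{equation}
Indeed, take pairs $(a_k,b_k)$ satisfying~\eqref{eq:free} for a
sequence $\eps_k\to0$. We may assume that $a_k$ converges. As $G$ is
transitive and locally $1$-transitive, there is a convergent
sequence~$f_k$ in~$G$ with $f_ka_k=x$. That sequence is
equicontinuous. Hence, for large~$k$, the relation
$f_kB_{2\eps_k}f_k^{-1}$ is contained in~$B_\theta$, and the mutual
distances of the coordinates of~$f_k^{-1}(x,z')$ exceed~$6\eps_k$, for
all~$z'$ under consideration. By Lemma~\ref{lem:rules}(2), the point
$y=f_kb_k$ satisfies~\eqref{eq:freex}.

Since $G$ is locally $2$-transitive, there is $\sigma\in(0,\theta)$
such that, whenever $d(x,x')\leq\sigma$, some $h\in V_\theta$ fixes
$y$ and sends $x$ to~$x'$. Let $d(z,z')\leq\theta$.
By~\eqref{eq:freex}, we have $(y,h^{-1}z')\go_\theta(x,h^{-1}z')$.
Conjugating by~$h$, we get $(y,z')\go_{3\theta}(x',z')$. Therefore,
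$$
(x,z')\go_{4\theta}(x',z')
\quad\text{whenever }d(x,x')\leq\sigma\text{ and }d(z,z')\leq\theta.
$$

The same argument applies to each of the $n+1$ coordinates of~$s$, and
we may take the same~$\sigma$ for all of them. Changing the
coordinates one after the other, we obtain $s\go_{4(n+1)\theta}t$ for
all~$t$ with $d(s,t)\leq\sigma$. Since $\theta$ is arbitrarily small,
Lemma~\ref{lem:open} shows that $G$ is locally $(n+1)$-transitive.
\end{proof}

\section{$n$-Transitivity on a manifold}\label{sec:perc}

We keep the notation of Section~\ref{sec:local}, and we use the
following three results.
\begin{itemize}
\item If a Polish group acts continuously and transitively on a Polish
space, then all orbit maps are open (Effros~\cite{Ef65}).
\item A second countable locally compact group acting continuously,
faithfully and transitively on a connected manifold is a Lie group
(Montgomery and Zippin~\cite[Chapter~VI]{MZ55}).
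\item Let $r\geq2$ and $N\geq rm+(q-1)(r-1)$. If the $m$-element
subsets of~$\{1,\ldots,N\}$ are coloured with $q$~colours, then there
are $r$ pairwise disjoint ones of the same colour (Alon, Frankl and
Lov\'asz~\cite{AFL86}).
\end{itemize}

The first lemma holds for any compact metric space~$X$.

\begin{lem}\label{lem:kneser}
Suppose that there are constants $c,K>0$ such that, for arbitrarily
large~$N$, there are moves $E_1,\ldots,E_N$ with
$$
\nm{E_i}\leq K/N\ \text{ for all }i,\quad\text{and}\quad
\nm{E_N\cdots E_1}\geq c.
$$
Then $G$ percolates.
\end{lem}

\begin{proof}
Suppose that $G$ does not percolate. Then there is $\eta_1>0$ such
that all powers of a move of norm less than~$\eta_1$ have norm less
than~$c$. Similarly, there is $\eta_2>0$ such that all powers of a
move of norm less than~$\eta_2$ have norm less than~$\eta_1$. Fix an
integer $r\geq2$ with $K/r<\eta_2$.

Let $\gamma>0$. Partition the compact space~$\SE$ into finitely many
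sets of diameter at most~$\gamma$, and let $q$ be their number. Take
moves $E_1,\ldots,E_N$ as in the statement, with $N$ so large that
$$
m=\lfloor N/r\rfloor-q\geq1\quad\text{and}\quad r(q+1)K/N\leq\gamma.
$$
For a subset~$A$ of~$\{1,\ldots,N\}$, let $E_A$ be the product, in the
natural order, of the moves~$E_i$ with $i\in A$. Colour each
$m$-element subset~$A$ by the member of the partition that
contains~$E_A$. Since $N\geq rm+rq$, there are pairwise disjoint
$m$-element subsets $A_1,\ldots,A_r$ of the same colour. The moves
$E_{A_1},\ldots,E_{A_r}$ are then within~$\gamma$ of each other, and
they have norm at most~$K/r$.

Let $A_0$ be the set of the remaining indices. It has at most $r(q+1)$
elements, so that $\nm{E_{A_0}}\leq\gamma$. The move
$E=E_{A_r}\cdots E_{A_1}E_{A_0}$ contains every~$E_i$. Hence $E^N$
contains $E_N\cdots E_1$. By the choice of~$\eta_1$, this forces
$\nm{E}\geq\eta_1$, and so
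$$
\nm{E_{A_r}\cdots E_{A_1}}\geq\eta_1-\gamma.
$$

Now let $\gamma$ tend to~$0$, the integer~$r$ being fixed. Along a
subsequence, the $r$ moves $E_{A_j}$ converge to one and the same
move~$D$, and $\nm{D}\leq K/r<\eta_2$. Every limit point of their
product is contained in~$D^r$. Hence $\nm{D^r}\geq\eta_1$, contrary to
the choice of~$\eta_2$.
\end{proof}

From now on, $X$ is a closed connected smooth manifold and $d$ is a
Riemannian distance.

\begin{lem}\label{lem:chain}
Suppose that $G$ is not locally compact, and that
$H=G\cap\Diff^1(X)$ acts transitively on~$X$. Then $G$ percolates.
\end{lem}

\begin{proof}
We first show that there are moves of arbitrarily small nonzero norm.
Let $\eps>0$. The set~$V_\eps$ is closed and stable under inversion.
If it were equicontinuous, it would be compact by Ascoli's theorem.
Hence there are $g_k\in V_\eps$ and two sequences $x_k$, $x_k'$ with
the same limit~$x$, such that $g_kx_k$ and $g_kx_k'$ have distinct
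limits $u$ and~$u'$. Let $C$ be a limit point of the
relations~$g_k^{-1}$. Then $x\in C(u)\cap C(u')$. The move $C^{-1}C$
contains $(u,u')$ and has norm at most~$2\eps$.

Choose, accordingly, moves~$D_j$ and pairs $(a_j,b_j)\in D_j$ such
that
$$
0<d(a_j,b_j)=\nm{D_j}\to0.
$$
We may assume that $a_j$ converges to a point~$a$. By means of a
chart, identify a neighborhood of~$a$ with an open subset of a
Euclidean space, in such a way that
$\frac12|x-y|\leq d(x,y)\leq2|x-y|$ there. Let $\Omega$ be a closed
Euclidean ball of center~$a$ in that chart.

The group~$H$ is closed in~$\Diff^1(X)$, hence Polish for the $C^1$
topology. Let $\SU$ be a neighborhood of the identity in~$H$, so small
that every $g\in\SU\SU^{-1}$ is $2$-Lipschitz on~$X$, maps $\Omega$
into the chart, and has its derivative within~$\frac12$ of the
identity on~$\Omega$. By the theorem of Effros, $\SU a$ contains a
closed ball $\Omega'\subset\Omega$ of center~$a$ and radius $R>0$. Any
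point of~$\Omega'$ can then be sent to any other one by an element
of~$\SU\SU^{-1}$.

Fix a large~$j$, and put $v=b_j-a_j$ and
$N=\lfloor R/(3|v|)\rfloor$. We may assume that $|a_j-a|\leq R/2$,
that $b_j\in\Omega'$, and that $N|v|\geq R/6$. Put $x_0=a_j$. Given
$x_{i-1}\in\Omega'$, choose $g_i\in\SU\SU^{-1}$ with $g_ia_j=x_{i-1}$,
and put $x_i=g_ib_j$. The mean value inequality gives
$$
|x_i-x_{i-1}-v|\leq|v|/2.
$$
It follows that $|x_i-x_0|\leq\frac32N|v|\leq R/2$ for $i\leq N$, so
that the construction can be carried on up to~$x_N$. It also follows
that $|x_N-x_0|\geq N|v|/2\geq R/12$.

The move $E_i=g_iD_jg_i^{-1}$ contains the pair~$(x_{i-1},x_i)$. Hence
$\nm{E_N\cdots E_1}\geq R/24$. On the other hand,
$$
\nm{E_i}\leq2\nm{D_j}\leq4|v|\leq\frac{4R}{3N}.
$$
Since $N$ tends to infinity with~$j$, Lemma~\ref{lem:kneser} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
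If $G$ is locally compact, it is a Lie group by the theorem of
Montgomery and Zippin. Suppose that it is not. Then $G$ percolates, by
Lemma~\ref{lem:chain}. The theorem of Effros, applied to the action
of~$G$ on~$F_2(X)$, shows that $G$ is locally $2$-transitive. By
Theorem~\ref{theo:local}, all orbits of~$G$ in~$F_n(X)$ are open, for
every~$n$. As $X$ is connected and of dimension at least~$2$, the
space~$F_n(X)$ is connected. It therefore consists of a single orbit.
\end{proof}

\section{Groups that contain the rotations of a sphere}
\label{sec:sphere}

Let $d\geq2$. For $r\in[0,\pi]$, denote by $\Delta_r$ the set of pairs
of points of~$S^d$ at spherical distance~$r$. These sets are the
orbits of~$\so_{d+1}(\R)$ in~$S^d\times S^d$. The following lemma is a
spherical analogue, for homeomorphisms, of the theorem of Beckman and
Quarles~\cite{BQ53}. We include a proof that covers all values of~$r$.

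\begin{lem}\label{lem:BQ}
Let $0<r<\pi$. A homeomorphism~$g$ of~$S^d$ that maps $\Delta_r$ onto
itself is an isometry.
\end{lem}

\begin{proof}
Suppose first that $r\neq\pi/2$. The spheres of radius~$r$ centered at
two distinct points $x$ and~$y$ meet in exactly one point~$m$ if and
only if $x$ and $y$ are the two points at distance~$r$ from~$m$ on a
great circle through~$m$. The map~$g$ therefore preserves such triples
$(x,m,y)$. They satisfy $x+y=2\cos(r)\,m$. Hence the coordinates
of~$g$ belong to the space~$W$ of all continuous functions~$f$ such
that
$$
f(x)+f(y)=2\cos(r)f(m)
$$
for all these triples. The space~$W$ is closed and invariant under
rotations. It is, therefore, the closed span of those spaces~$H_k$ of
spherical harmonics of degree~$k$ that it contains.

Every homogeneous polynomial in two variables is the restriction of a
harmonic homogeneous polynomial in three variables. Thus, on a great
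circle with angular coordinate~$\phi$, some element of~$H_k$ restricts
to~$1$ if $k$ is even, and to~$\cos3\phi$ if $k\geq3$ is odd. If $H_k$
were contained in~$W$, we would get $\cos r=1$ in the first case, and
$\cos3r=\cos r$ in the second. Both are false. Hence $W\subset H_1$,
the map~$g$ is linear, and it is an isometry.

Suppose now that $r=\pi/2$. Then $g$ maps orthonormal bases to
orthonormal bases. Fix $y\in S^d$. The nonnegative function
$f(x)=\langle gx,gy\rangle^2$ has sum~$1$ over every orthonormal basis
of~$\R^{d+1}$. As $d+1\geq3$, Gleason's theorem~\cite{Gl57} says that
such a function is a positive semidefinite quadratic form of
trace~$1$. Since $f(y)=1$, we have $f(x)=\langle x,y\rangle^2$. By
continuity, $\langle gx,gy\rangle=\langle x,y\rangle$ on the connected
set of pairs with $\langle x,y\rangle>0$. Moreover, $g(-x)=-g(x)$
because $g$ is injective. Hence $g$ is an isometry.
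\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:sphere}]
Let $L$ be the subgroup of~$G$ generated by the conjugates
of~$\so_{d+1}(\R)$. It is path connected. Each of its orbits
in~$S^d\times S^d$ is, therefore, the union of the sets~$\Delta_r$ for
$r$ in some interval.

Suppose that none of these intervals contains~$(0,\pi)$. Then there is
$r\in(0,\pi)$ such that $L$ preserves the set of pairs at distance
less than~$r$, or the set of pairs at distance at most~$r$. In both
cases, $L$ preserves the boundary~$\Delta_r$ of that set. By
Lemma~\ref{lem:BQ}, $L=\so_{d+1}(\R)$. As $L$ is normal in~$G$, every
$g\in G$ permutes the sets~$\Delta_r$, by a homeomorphism
of~$[0,\pi]$ that fixes~$0$. That homeomorphism fixes~$\pi$, so that
$g$ commutes with the antipodal map. Now $\Delta_{\pi/2}$ is the only
one of the sets~$\Delta_r$ that is stable under $(x,y)\mapsto(x,-y)$.
Hence $g$ preserves it, and is an isometry. In this case, $G$ is a
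closed subgroup of~$\oo_{d+1}(\R)$, and statement~(1) holds.

We may thus assume that the pairs at distance in~$(0,\pi)$ all lie in
one orbit of~$G$. If $G$ does not preserve~$\Delta_\pi$, then $G$ is
$2$-transitive on~$S^d$, and Theorem~\ref{theo:main} gives statement
(1) or~(2).

If $G$ preserves~$\Delta_\pi$, then it commutes with the antipodal
map, and its image~$G'$ in~$\Homeo(\P^d(\R))$ is $2$-transitive. The
centralizer of the antipodal map in~$\Homeo(S^d)$ is a double cover
of~$\Homeo(\P^d(\R))$. Hence $G'$ is closed, and $G$ is a Lie group if
$G'$ is one. The rotations act smoothly and transitively
on~$\P^d(\R)$. Theorem~\ref{theo:main}, applied to~$G'$, then gives
statement (1) or~(3).
\end{proof}

\end{document}
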